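# A noncommutative Ornstein theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an isomorphism theorem for state-preserving automorphisms of von Neumann algebras generated by a local net of finite-dimensional algebras. Suppose the centres of the local algebras have zero entropy density and form classical Bernoulli processes. Then the system is a quantum Bernoulli shift, and its entropy and modular point spectrum are complete invariants. Both hypotheses are necessary for any net that computes the entropy. This classifies type III tensor shifts of finite entropy and gives a quantum Friedman–Ornstein theorem. It also shows that Jones shifts and canonical shifts of finite-depth subfactors are Bernoulli. On the other hand, Ornstein's theorem on factors of Bernoulli shifts fails for invariant subfactors.

## 1. Introduction

A *system* $(M,\varphi,\alpha)$ is a von Neumann algebra with a faithful normal state and a state-preserving automorphism. A *conjugacy* is an isomorphism that preserves the states and intertwines the automorphisms.

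Let $\rho$ be a faithful density operator on a separable Hilbert space $\mathcal H$, with entropy $0<S(\rho)<\infty$. The *tensor shift* over $\rho$ is translation on $\bigotimes_{\mathbb Z}(B(\mathcal H),\rho)$. This factor has type III unless $\rho$ is scalar. For finite-dimensional $\mathcal H$, the restriction to the centralizer is a *Connes–Størmer shift* of the hyperfinite II$_1$ factor. We call both kinds *quantum Bernoulli shifts*.

Which systems are quantum Bernoulli shifts, and when are two of them conjugate? Classically, entropy classifies Bernoulli shifts [Or], and mixing Markov chains are Bernoulli [FO].

### Previous results

Kümmerer and Maassen [KM] used wave operators to conjugate asymptotically complete quantum Markov chains to tensor shifts. Gohm [Go] obtained such a conjugacy for ergodic completely positive maps with an invariant vector state. Dey and Gohm [DG], our starting point, identified the intertwiner as a characteristic function. These methods compare a chain with a tensor shift supplied by its construction. They do not classify by entropy.

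Connes and Størmer [CS] showed that entropy is an invariant of their shifts. Pimsner and Popa [PP] identified the shift on Jones projections with a Connes–Størmer shift when the index exceeds 4. For smaller index, for canonical shifts and for binary shifts, the entropy has been computed [PP, Ch, NS].

The strongest previous result is the recent theorem of Nicoara and Popa [NP]: *Connes–Størmer shifts of equal entropy are conjugate.* They construct an isomorphism of classical Bernoulli shifts that preserves certain measure-preserving equivalence relations. Their conjugacy also preserves the Cartan subalgebras, which ours need not do.

### New results

For a finite-dimensional subalgebra $A$, let $Z(A)$ be its centre and $H(A)$ the von Neumann entropy of $\varphi|_A$.

**Definition.** A *local structure* on a system is a family of finite-dimensional unital \*-subalgebras $M(I)$, indexed by finite intervals $I\subset\mathbb Z$, with the following properties. We write $M(n)=M([0,n))$.

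1. The $M(I)$ increase with $I$ and generate $M$, and $\alpha(M(I))=M(I+1)$.
2. Each $M(I)$ is invariant under the modular group $\sigma^\varphi$.
3. Algebras of disjoint intervals commute.
4. The limits $h=\lim H(M(n))/n$ and $c=\lim H(Z(M(n)))/n$ exist, and $0<h<\infty$.

The structure is *independent* if $\varphi(ab)=\varphi(a)\varphi(b)$ for $a,b$ in algebras of disjoint intervals.

For each $n$, the centres of the algebras $M([tn,(t+1)n))$, $t\in\mathbb Z$, define a classical stationary process. Consider the condition

**(B)** each of these processes is isomorphic to a (possibly trivial) Bernoulli shift.

Independent structures satisfy (B). Let $\Gamma\subset\mathbb R$ be the group generated by the logarithms of the eigenvalues of the modular operator. It is a conjugacy invariant.

**Theorem A.** *Two systems with local structures satisfying* (B) *and $c=0$ are conjugate if and only if they have the same $h$ and the same $\Gamma$. Such a system is conjugate to a Connes–Størmer shift if $\Gamma=0$, and to a tensor shift if $\Gamma\ne0$.*

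For the converse, consider finite partitions of unity $\xi$ in the centralizer whose $\alpha^n$-translates commute. Let $h_{\rm ab}$ be the supremum, over $n$ and $\xi$, of $1/n$ times the Kolmogorov–Sinai entropy of the resulting process. This is a conjugacy invariant.

**Theorem B.** *Every local structure satisfies $h-c\le h_{\rm ab}\le h$, and independent ones satisfy $h_{\rm ab}=h$. If $h_{\rm ab}=h$, the system is conjugate to a quantum Bernoulli shift if and only if* (B) *holds and $c=0$.*

**Corollary C.**

1. *The tensor shifts over $\rho$ and $\rho'$ are conjugate if and only if $S(\rho)=S(\rho')$ and their eigenvalue ratios generate the same group. In that case the corresponding Bernoulli actions of every countable group containing $\mathbb Z$ are conjugate, as are their restrictions to the centralizers.*
2. *The shift of a quantum spin chain, in the Gibbs state of a translation-invariant finite-range interaction with commuting terms, is conjugate to a tensor shift. These systems are classified by mean entropy and $\Gamma$.*
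3. *The following two-sided shifts are conjugate to Connes–Størmer shifts:*
   - *the shift on Jones projections of index $\lambda\in(1,4]$, with entropy $\frac12\log\lambda$;*
   - *the canonical shift of a finite-depth subfactor of index $\lambda>1$, with entropy $\log\lambda$;*
   - *every binary shift with finite nonempty anticommutation set, with entropy $\frac12\log2$.*
4. *The tracial 3-shift has an invariant II$_1$ subfactor, with an independent local structure, on which the shift is not conjugate to any quantum Bernoulli shift.*

Commuting interactions are the ones underlying quantum Markov states (see [FM]), so part 2 is a Friedman–Ornstein theorem. Noncommuting interactions are not covered. The preprint [Mo] announces a classification of faithful product states by entropy alone, but the invariance of $\Gamma$ shows that the second invariant cannot be dropped.

### Method

A block code will be a matrix algebra embedded almost unitally in both systems. We improve codes in two ways. Section 5 enlarges a code until it almost contains most translates of a given element $x$. Section 6 modifies it so that the images of these translates are close to the translates of a single element $y$. Both steps introduce a classical label, which Section 4 absorbs into a matrix algebra. A back-and-forth argument then gives the conjugacy.

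Several ideas have precedents. Extremality comes from classical Ornstein theory, and matching by Birkhoff's theorem also occurs in [NP, Lemma 3.4]. The boxes in Section 5 were suggested by embezzling states [vDH]. Lemma 6.1 is a quantitative relative of Connes' Rokhlin lemma [Co]. The invariant $2h-c$ in Section 8 is akin to the entropy of [AF].

## 2. Preliminaries

**Degrees.** Put $\|x\|_2=\varphi(x^*x)^{1/2}$. An element $x$ is *homogeneous of degree $u$* if $\sigma_t^\varphi(x)=e^{-itu}x$. For such $x$ and any $y$, the KMS condition gives
$$\varphi(xy)=e^{-u}\varphi(yx),\qquad \|x^*\|_2=e^{-u/2}\|x\|_2,\qquad \|yx\|_2\le e^{u/2}\|x\|\,\|y\|_2. \tag{2.1}$$
Elements of degree 0 are *neutral*, and $\varphi$ is tracial on them. We treat commuting neutral projections as events, and call $\varphi(p)$ the *mass* of $p$. An element is *local* if it lies in some $M(I)$.

Let $A$ be a finite-dimensional $\sigma^\varphi$-invariant \*-subalgebra, whose unit need not be 1. Write $\varphi|_A=\operatorname{Tr}(e^{-J_A}\,\cdot)$, where $\operatorname{Tr}$ is 1 on minimal projections. Then $a\in A$ has degree $u$ exactly when $[J_A,a]=ua$. For unital $A$ we have $H(A)=\varphi(J_A)$. Let $A^0$ denote the neutral part of $A$.

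By Takesaki's theorem, the orthogonal projection $E_A$ onto $A$ is a completely positive contraction preserving degrees. Hence every homogeneous contraction is a $\|\cdot\|_2$-limit of local contractions of the same degree. In particular, $\Gamma$ is generated by the degrees of nonzero local elements, and is countable.

We use the following conditional independence repeatedly:
$$\varphi(ab)=\varphi\big(E_{Z(A)}(a)\,b\big)\qquad(a\in A,\ b\in A'\cap M). \tag{2.2}$$
Indeed, on each matrix summand of $A$, the functional $a\mapsto\varphi(ab)$ satisfies the first identity in (2.1). That identity determines it up to a scalar.

**Cells.** A *cell* is a full matrix algebra $P$ with a faithful state $\varphi_P$ whose degrees lie in $\Gamma$. A *flat* cell is a matrix algebra $\mathbb M_d$ with its normalized trace.

An *embedding* of $P$, or of $P\otimes\mathbb C^m$, is a degree-preserving \*-homomorphism $\pi$ into $M$. Here $\mathbb C^m$ has degree 0, and $\pi$ need not be unital or injective. Its *defect* is $1-\varphi(\pi(1))$. For a cell, (2.2) gives
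$$\varphi(\pi(a)b)=\varphi_P(a)\,\varphi(\pi(1)b)\qquad(b\in\pi(P)'\cap M). \tag{2.3}$$
Most error estimates use the following observation:
$$\|a-b\|_2\le2\varphi(1-G)^{1/2}\quad\text{if } \|a\|,\|b\|\le1,\ G\text{ is a projection, and } aG=bG. \tag{2.4}$$

**Classical facts.** For laws on words of length $k$, let $\bar d_k$ be the least expected normalized Hamming distance over all couplings. We use three results.

- Factors of Bernoulli shifts are Bernoulli [Or].
- An ergodic finite-valued process $W$ is Bernoulli if and only if $\lim_{K}\limsup_k\bar d_k(W,W^{(K)})=0$, where $W^{(K)}$ concatenates independent copies of $(W_0,\dots,W_{K-1})$ [Sh, Or].
- If $\nu$ is a product measure, then $\bar d_k(\mu,\nu)^2\le D(\mu\|\nu)/2k$ [Ma].

Assume (B). A neutral partition of unity in $M(n)$ defines a process $W$ under $\alpha^n$. By (2.2), $W$ is obtained from the centre process by randomizing each coordinate independently. It is therefore a factor of a Bernoulli shift, so it is Bernoulli and in particular mixing.

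Moreover, if finite-valued variables $\zeta_k$ are jointly distributed with $W_0,\dots,W_{k-1}$ and $H(\zeta_k)=o(k)$, then
$$\mathbb E\,\bar d_k\big(\operatorname{Law}(W\mid\zeta_k),\operatorname{Law}(W)\big)\to0. \tag{2.5}$$
To see this, couple $W$ within $\varepsilon$ to $W^{(K)}$. The mean relative entropy of $\operatorname{Law}(W^{(K)}\mid\zeta_k)$ with respect to $\operatorname{Law}(W^{(K)})$ is at most $H(\zeta_k)$. Marton's inequality, applied to blocks, bounds the left side of (2.5) by $2\varepsilon+O(\sqrt{KH(\zeta_k)/k})$.

*In Sections 3–7, all systems satisfy* (B) *and $c=0$.*

## 3. Spare slots and available room

**The spare-slot rule.** Let $\pi_0,\pi_1,\dots$ be finitely many embeddings of a cell $P$ in algebras of disjoint intervals, called *slots*. Slot $t$ *succeeds* on the event $s_t=\pi_t(1)$. Let $s$ be the event that at least $k$ slots succeed.

Fix an atom of the $s_t$ under $s$. For $0\le t<k$, send the $t$-th factor of $P^{\otimes k}$ to slot $t$ if that slot succeeds. Send the remaining factors, in order, to the first successful slots of index at least $k$. Summing over atoms gives an embedding $\Pi$ of $P^{\otimes k}$ with
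$$\Pi(1)=s,\qquad \Pi(a^{(t)})\,s_ts=\pi_t(a)\,s_ts, \tag{3.1}$$
where $a^{(t)}$ denotes $a$ in the $t$-th factor. The slots used are the first $k$ successful ones.

Suppose $\pi:P\to M(\ell)$ has defect $\delta<1$, and use the $\lceil\lambda k\rceil$ slots $\pi_t=\alpha^{t\ell}\pi$, where $\lambda(1-\delta)>1$. By the ergodic theorem, the defect of $\Pi$ tends to 0. If $\delta\le\eta$ and $0<\eta\le\frac14$, we may take $\lambda=1+2\eta$.

**Lemma 3.1.** *Fix cells $P$ and $L$. Let $n=n(k)$, with $n/k$ bounded above and away from 0. Suppose $Q=P^{\otimes k}\otimes L$ is embedded in $M(n)$ with unit $s$. Write*
$$sM(n)s=Q\otimes A,\qquad A^0=\bigoplus_\zeta\mathbb M_{n_\zeta},$$
*and regard $\zeta$ as a random variable, with one extra value on $1-s$. Then $H(\zeta)=o(k)$. After discarding summands of total mass $o(1)$, at most $e^{o(k)}$ summands remain, and they satisfy, uniformly,*
$$\log n_\zeta=hn-kH(P)+o(k).$$

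*Proof.* Let $J=J_{M(n)}$. Fix $m$, put $r=\lfloor n/m\rfloor$, and set
$$K=\sum_{t<r}\alpha^{tm}\big(J_{M(m)}-J_{Z(M(m))}\big).$$
Then $J-K$ commutes with the $r$ blocks $\alpha^{tm}(M(m))$. Let $\chi$ be the partition generated by $J-K$, by $Z(M(n))$ and by the centres of the blocks. Let $\xi$ be the join of maximal neutral partitions of the blocks.

By (2.2), $\mathbb P(\xi\mid\chi)=e^{-K}$. Also $\mathbb P(\xi,\chi)\ge e^{-J}$, because $J$ is constant on each atom of $(\xi,\chi)$. Thus $J-K\ge-\log\mathbb P(\chi)\ge0$. Since $c=0$,
$$H(\chi)\le\varphi(J-K)=H(M(n))-r\big(H(M(m))-H(Z(M(m)))\big)\le\delta_mn+o(n),$$
where $\delta_m\to0$ as $m\to\infty$. For fixed $m$, the variable $K$ takes polynomially many values, and $K/r$ converges in probability to its mean. Letting $m\to\infty$, we conclude that $J/n\to h$ in probability, and that the partition generated by $J$ and $Z(M(n))$ has entropy $o(n)$.

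By (2.3), $Js=J_Q+J_A$. The variable $J_Q$ takes polynomially many values and equals $kH(P)+o(k)$ in probability. The centre of $A^0$ is generated by $Z(M(n))s$ and $J_A$. Hence $H(\zeta)=o(k)$, and so $-\log\varphi(\zeta)=o(k)$ in probability. The identity $\varphi(\zeta)=n_\zeta e^{-J_A}$ finishes the proof. ∎

We record two consequences.

**(R1)** If the defects in Lemma 3.1 tend to 0, then $hn-kH(P)\ge-o(k)$. This holds because $n_\zeta\ge1$.

**(R2)** Flat cells $\mathbb M_d$ with $d\le e^{hn/2}$ embed in $M(n)$ with defect tending to 0, uniformly in $d$. To see this, take $P=L=\mathbb C$ and put as many copies of $\mathbb M_d$ as fit into each summand of $M(n)^0$.

## 4. Absorbing a classical label

Let $\pi:P\otimes\mathbb C^m\to M(\ell)$ be an embedding, and put $\pi_t=\alpha^{t\ell}\pi$. Its *label process* is defined by $W_t=v$ on $\pi_t(1\otimes\delta_v)$, and $W_t=1$ on $1-\pi_t(1)$.

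Put $D=(2m)^k$ and let $w=(w_t)_{t<k}:\{1,\dots,D\}\to\{1,\dots,m\}^k$ be a map. Its *law* is the image of the uniform measure. Every law on $\{1,\dots,m\}^k$ is within $2^{-k}$ in total variation of the law of some $w$. For $a=(a_1,\dots,a_m)\in P\otimes\mathbb C^m$, put
$$a^{[t]}=\sum_{b=1}^D a_{w_t(b)}^{(t)}\otimes e_{bb}\in P^{\otimes k}\otimes\mathbb M_D.$$
If $a$ is a contraction of degree $u$, so is $a^{[t]}$.

**Lemma 4.1.** *Suppose $\pi$ has defect at most $\eta\le\frac14$, and $\log(2m)\le\eta\ell$. For each $k$, choose $w$ with law within $\eta+o(1)$ of that of $W$ in $\bar d_k$. Then there are embeddings*
$$\Theta:P^{\otimes k}\otimes\mathbb M_D\to M(n),\qquad n=\lceil(1+2\eta+2\eta/h)k\rceil\ell,$$
*with defect tending to 0, and neutral projections $G_t$, such that*
$$\Theta(a^{[t]})G_t=\pi_t(a)G_t\ \text{ for all }a,\qquad \frac1k\sum_{t<k}\varphi(1-G_t)\le2\eta+o(1).$$

*Proof.* Apply the spare-slot rule to $\pi(\cdot\otimes1)$ with $\lceil(1+2\eta)k\rceil$ slots, obtaining $\Pi$. Now regard $\Pi$ as an embedding in the larger algebra $M(n)$. By (R1) and Lemma 3.1, outside mass $o(1)$ we have $\log n_\zeta\ge2\eta\ell k-o(k)$. Hence $D/n_\zeta\to0$ there.

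The variables $W_t$ and $s_t$, cut by $s$, lie in $A^0$. In each summand $\mathbb M_{n_\zeta}$ choose a basis diagonalizing them. The state is tracial on this summand, so the empirical law of $W$ on the basis is $\operatorname{Law}(W\mid\zeta)$.

Discard fewer than $D$ basis vectors, leaving $Dq$ of them. Match these bijectively with pairs $(b,i)\in\{1,\dots,D\}\times\{1,\dots,q\}$, so as to minimize the mean normalized Hamming distance between $W$ and $w(b)$. By Birkhoff's theorem on doubly stochastic matrices, the minimum is the $\bar d_k$-distance of the two empirical laws. By (2.5), its average over $\zeta$ is at most $\eta+o(1)$.

Let $\mathbb M_D$ act on the index $b$. This embeds $\mathbb M_D$ in $A^0$, and its product with $\Pi$ is $\Theta$. Let $G_t\in A^0$ be the sum of the retained basis projections on which $s_t=1$ and $W_t=w_t(b)$. The required identity follows from (3.1). The mass bound follows from the matching and from $\varphi(1-s_t)\le\eta$. ∎

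## 5. Codes and their extension

Let $(M,\varphi,\alpha)$ and $(N,\psi,\beta)$ have the same $h$ and $\Gamma$. A *code* of length $\ell$ is a cell $P$ with embeddings $\iota:P\to M(\ell)$ and $\kappa:P\to N(\ell)$. Its defect is the larger of the two defects. For contractions $x\in M$ and $y\in N$ of the same degree $u$, define
$$\operatorname{err}(x,y)^2=\frac1\ell\sum_{g=0}^{\ell-1}\min_a\Big(\|\alpha^gx-\iota(a)\|_2^2+\|\beta^gy-\kappa(a)\|_2^2\Big),$$
where $a$ ranges over contractions of degree $u$ in $P$. Define $\operatorname{err}(x)$ in the same way, omitting the second term.

A finite list of triples $(x_\nu,y_\nu,\varepsilon_\nu)$ is *admissible* if there is a sequence of codes, with lengths tending to infinity and defects tending to 0, such that $\limsup\operatorname{err}(x_\nu,y_\nu)<\varepsilon_\nu$ for all $\nu$. We call such a sequence a *witness*. The empty list is admissible, with $P=\mathbb C$.

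Below, constants in $O(\cdot)$ depend only on $h$ and on the degrees of $x$ and the $x_\nu$.

**Proposition 5.1.** *For every admissible list and every homogeneous contraction $x\in M$, there is a witness with $\operatorname{err}(x)\to0$.*

*Proof.* By local approximation and a diagonal argument, it suffices to prove the following statement.

> Let $x$ be local, and let $(P,\iota,\kappa)$ be a code of length $\ell$ and defect at most $\eta$, where $0<\eta\le\frac18$. Then there are codes of arbitrarily large length and arbitrarily small defect in which $\operatorname{err}(x)=O(\sqrt\eta)$ and each $\operatorname{err}(x_\nu,y_\nu)$ has increased by at most $O(\sqrt\eta)$.

In Steps 1–4, $k\to\infty$.

*Step 1: the spectral distribution of the commutant is almost $\Gamma$-invariant.* Embed $Q=P^{\otimes k}$ by the spare-slot rule, using $\lceil(1+2\eta)k\rceil$ slots. Append an interval of length $\lceil\eta k\rceil$, and let $n$ be the total length. Write $sM(n)s=Q\otimes A$.

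For a summand $z$ of $A$, let $\mu(z,v)$ be the mass of the eigenspace $\{J_A=v\}$. Its dimension is $n(z,v)=e^v\mu(z,v)$. By (R1) and Lemma 3.1, $n(z,v)\to\infty$ in probability. We claim that
$$\sum_{z,v}|\mu(z,v+u)-\mu(z,v)|\to0\qquad(u\in\Gamma). \tag{5.1}$$

The $u$ satisfying (5.1) form a group, so we may assume that $u\ne0$ is the degree of a local matrix unit. That matrix unit gives an embedding, of defect less than 1, of a $2\times2$ cell with degrees $0,\pm u$. By the spare-slot rule, the $k'$-th tensor power of this cell embeds in the appended interval with defect $o(1)$, for some $k'\to\infty$. Multiplying by $s$ embeds it in $A$.

On the unit of this embedding, $J_A=uX+X'$, where $X$ is binomial with $k'$ trials and a fixed parameter in $(0,1)$. By (2.3), $X$ is independent of $(X',z)$. The law of $X$ is asymptotically invariant under translation by 1, which proves (5.1).

*Step 2: translates of $x$ change $J_A$ boundedly.* When $\alpha^gx\in M(n)$, put $x_g=s\,\alpha^g(x)\,s$. We claim that $x_g$ is a sum of eigenvectors of $[J_A,\cdot]$ with eigenvalues in a finite set $\Sigma\subset\Gamma$ independent of $g$ and $k$.

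In each slot, consider the partition consisting of failure and the images of the spectral projections of $J_P$. The variable $J_Q$ is the sum of the values of $J_P$ in the first $k$ successful slots. The element $\alpha^gx$ commutes with all but at most $r$ of these partitions, where $r$ depends only on $x$.

If two outcomes under $s$ differ in at most $r$ slots, their sums differ by replacing at most $r$ terms. So the possible changes of $J_Q$ lie in a fixed finite subset of $\Gamma$. Since $x$ is homogeneous and $J_A=J_{M(n)}s-J_Q$, the claim follows.

*Step 3: boxes.* The group generated by $\Sigma$ is free abelian of finite rank. Choose a box $\Lambda$ in it such that $\Lambda^\circ=\{v\in\Lambda:v+\Sigma\subset\Lambda\}$ has at least $(1-\eta)|\Lambda|$ points. Partition $\mathbb R$ into translates $\tau+\Lambda$.

Choose $C$ so large that $m_v=\lceil Ce^v\rceil\le(1+\eta)Ce^v$ for all $v\in\Lambda$. Let $L$ be the cell acting on $\bigoplus_{v\in\Lambda}\mathbb C^{m_v}$, with density proportional to $e^{-v}$ on the $v$-th piece.

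For each $z$ and $\tau$, put $q=\min_{v\in\Lambda}\lfloor n(z,\tau+v)/m_v\rfloor$. Choose a subspace $\mathbb C^{m_v}\otimes\mathbb C^q$ of each eigenspace $(z,\tau+v)$. Letting $L$ act on the first tensor factors embeds $L$ in $A$. Call its unit $s'$. The mass covered in a nonzero eigenspace $(z,\tau+v)$ is at least
$$\frac{\min_{v'\in\Lambda}\mu(z,\tau+v')}{1+\eta}-\frac{m_v}{n(z,\tau+v)}\,\mu(z,\tau+v).$$
Summing over the eigenspaces of large dimension and using (5.1) gives $\varphi(1-s')\le\eta+o(1)$.

Let $R$ equal $\tau$ on the event $J_A\in\tau+\Lambda$. Write $s'M(n)s'=Q\otimes L\otimes B$. By construction $J_B=Rs'+\text{const}$. Therefore $Q\otimes L\otimes B^0$ is exactly the commutant of $R$ in $s'M(n)s'$.

Let $p$ be the event $J_A\in\bigcup_\tau(\tau+\Lambda^\circ)$. By (5.1), $\varphi(1-p)\le\eta+o(1)$. By Step 2, $x_gp$ commutes with $R$. Using (2.1), for large $k$ we obtain
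$$s'x_gps'\in Q\otimes L\otimes B^0,\qquad\|\alpha^gx-s'x_gps'\|_2=O(\sqrt\eta). \tag{5.2}$$

*Step 4: equalizing the summands.* Apply Lemma 3.1 to $Q\otimes L$. After discarding mass $o(1)$, the algebra $B^0$ has $m=e^{o(k)}$ summands, of sizes $n_\zeta=\exp(hn-kH(P)+o(k))$. Put
$$d=\lceil\exp(hn-kH(P)+\eta k)\rceil,\qquad a_\zeta=\lceil d/n_\zeta\rceil=e^{\eta k+o(k)}.$$

Append an interval of length $\lceil6\eta k/h\rceil$, and let $\ell'$ be the new total length. By (R2), this interval contains a flat cell of size $\lfloor e^{3\eta k}\rfloor$ with defect $o(1)$. For each $\zeta$, put as many copies of $\mathbb M_{a_\zeta}$ as fit into that cell, and take a corner $\mathbb M_d$ of $\mathbb M_{n_\zeta}\otimes\mathbb M_{a_\zeta}$. These operations lose mass $o(1)$.

With $P'=Q\otimes L\otimes\mathbb M_d$, we have constructed an embedding
$$\iota':P'\otimes\mathbb C^m\to M(\ell')$$
of defect at most $2\eta$. Its range contains the compression by $\iota'(1)$ of every element of $Q\otimes L\otimes B^0$. By (5.2), for all but a fraction $O(\eta)$ of the $g<\ell'$, the element $\alpha^gx$ is within $O(\sqrt\eta)$ of the image of a contraction of the same degree.

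Now carry out the embedding constructions of Steps 1, 3 and 4 in $N$, starting from $\kappa$ and using the *same* $L$ and $d$. This is possible because $\Gamma$ and $h$ are the same. Summing over the labels gives an embedding $\kappa':P'\to N(\ell')$ of defect at most $2\eta$. On $Q$, both $\iota'$ and $\kappa'$ are the spare-slot embeddings cut by their new units.

*Step 5: removing the label.* Fix $k$ so large that the above estimates hold and $\log(2m)\le\eta\ell'$. Apply Lemma 4.1 to $\iota'$, with $2\eta$ in place of $\eta$, with $k_1$ copies, and with $w$ approximating the label process. This embeds $P'^{\otimes k_1}\otimes\mathbb M_D$ in $M$.

In $N$, embed $P'^{\otimes k_1}$ by the spare-slot rule and embed $\mathbb M_D$ in an appended interval by (R2). Padding to a common length $(1+O(\eta))k_1\ell'$ gives codes whose defect tends to 0 as $k_1\to\infty$.

For an element $a$ independent of the label, $a^{[t]}=a^{(t)}\otimes1$. So the old minimizers for $(x_\nu,y_\nu)$ can be reused in every copy of $P$. By (3.1), Lemma 4.1 and (2.4), their images differ from the appropriate translates of the old images by $O(\sqrt\eta)$ in root mean square. The same estimate applies in $M$ to the approximants of $\alpha^gx$ from Step 4. Spare slots and appended intervals make up a fraction $O(\eta)$ of the sites, and there we use $a=0$. This proves the statement. ∎

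## 6. Making a code stationary

A code treats different positions in its block differently. Classically, one removes this dependence by letting the process mark where its blocks begin. Here we are not given a local projection whose translates all commute. Instead we use markers in an auxiliary matrix algebra, and rotate them close to the translates of one projection.

**Lemma 6.1.** *For every $\theta>0$ there are integers $b,m$ with $b\le\theta m$ and $\log m\le\theta b$, a neutral projection $e\in N$, and a neutral unitary $U\in N(b)\otimes\mathbb M_m$, such that*
$$\|U-1\|_2\le\theta,\qquad\sum_{t=0}^{b-1}\big\|U^*(1\otimes e_{tt})U-\beta^t(e)\otimes1\big\|_2^2\le\theta\,\frac bm.$$
*The norms refer to $\psi\otimes\operatorname{tr}$, and matrix units are indexed from 0.*

*Proof.* Fix a small $\delta>0$. By (R2), for large $r$ the flat cell of size $d=\lfloor e^{hr/2}\rfloor$ embeds in $N(r)$ with defect at most $\delta$. We may also assume $2r\sum_{j\ge1}d^{-j/2}\le\delta$.

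Place translates of this cell in the slots $[2ri,2ri+r)$, for $0\le i<2n$. Let $s_i$ be the unit of the $i$-th copy, and let $q_i$ be its matrix unit $e_{00}$ ("slot $i$ shows 0").

Let $s$ be the event that, for every $j\le2n$, at least half of the first $j$ slots succeed. The maximal ergodic inequality gives $\psi(1-s)\le2\delta$. On $s$, the first $n$ successful slots carry a flat cell of size $m=d^n$, with matrix units $E_{aa'}\in N(4rn)$. Let $e=E_{00}$ be the event, under $s$, that all these slots show 0. Then $\psi(e)\le1/m$. Put $b=n^2$. We claim that, as $n\to\infty$,
$$m\sum_{0<g<b}\psi(e\,\beta^ge)\le\delta+o(1). \tag{6.1}$$

*The case $g\ge r$.* The first $j=\min(2n,\lfloor(g+r)/2r\rfloor)\ge1$ slots lie to the left of $g$. On $e$, at least $\lceil j/2\rceil$ of them succeed, and the first $\lceil j/2\rceil$ successful ones show 0. By (2.3), $\psi(e\,\beta^ge)\le d^{-j/2}/m$. So these $g$ contribute at most $\delta+bd^{-n}$ to (6.1).

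*The case $0<g<r$.* Put $p_i=1-s_i+q_i$. Then $\beta^ge\le\prod_{i<n}\beta^gp_i$. The projections $s_i$, $q_i$ and $\beta^gp_i$ lie in $N([2ri,2r(i+1)))$. Let $T_i$ be the expectation onto the centre of that algebra. With the convention $0/0=1$, set
$$R_i=s_i\frac{T_i(q_i\,\beta^gp_i)}{T_i(q_i)}+(1-s_i)\frac{T_i((1-s_i)\,\beta^gp_i)}{T_i(1-s_i)}.$$
These variables form an ergodic classical process with values in $[0,1]$. Expand $e$ over success patterns, and use (2.2) together with $T_i(q_i)=T_i(s_i)/d$. This gives
$$m\,\psi(e\,\beta^ge)\le m\,\psi\Big(e\prod_{i<n}\beta^gp_i\Big)=\psi\Big(s\prod_{i<n}R_i\Big).$$
The right side tends to 0 unless $R_0=1$. If $R_0=1$, then $p_0\le\beta^gp_0$, and so $p_0=\beta^gp_0$ because the masses agree. The process $(p_i)$ would then be periodic. But it is mixing and $0<\psi(p_0)<1$. This proves (6.1).

For $0\le t\le b-4rn$, put $v_t=\sum_a\beta^t(E_{a0})\otimes e_{ta}$. Then
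$$v_t^*v_t=\beta^t(e)\otimes1,\qquad v_tv_t^*=f_t:=\beta^t(s)\otimes e_{tt}.$$
Let $v=\sum v_t$ and $f=\sum f_t$. The elements $v_tv_{t'}^*$ are mutually orthogonal, so (6.1) gives
$$\|vv^*-f\|_2^2=\sum_{t\ne t'}\psi(\beta^te\,\beta^{t'}e)\le2(\delta+o(1))\,b/m.$$

In the finite-dimensional algebra $N(b)^0\otimes\mathbb M_m$, write $v=(vv^*)^{1/2}U$, with $U$ unitary and equal to 1 off the join of the two supports of $v$. That join has mass at most $2b/m$, so $\|U-1\|_2\to0$. Since $fv=v$ and $|\sqrt\lambda-1|\le|\lambda-1|$,
$$\sum_t\|U^*f_tU-\beta^t(e)\otimes1\|_2^2\le4\sum_t\|v_t-f_tU\|_2^2=4\|v-fU\|_2^2\le4\|vv^*-f\|_2^2.$$

Finally, $\|1\otimes e_{tt}-f_t\|_2^2\le2\delta/m$, and each of the $o(b)$ omitted values of $t$ contributes at most $2/m$. Also $b/m\to0$ and $(\log m)/b\to0$. Take $\delta$ small and then $n$ large. ∎

We also need an elementary inequality. Let $(p_i)$ and $(p_i')$ each be a finite commuting family of neutral projections. For any Boolean function $f$,
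$$\|f(p)-f(p')\|_2^2\le\sum_i\|p_i-p_i'\|_2^2. \tag{6.2}$$
Indeed, the traces of products of an atom of $(p_i)$ with an atom of $(p'_i)$ form a coupling of the two laws. For this coupling, (6.2) is the union bound.

**Proposition 6.2.** *Given an admissible list, a homogeneous contraction $x\in M$ and $\varepsilon>0$, there is a contraction $y\in N$ of the same degree such that the list remains admissible when $(x,y,\varepsilon)$ is added.*

*Proof.* Let $\eta>0$ be small. By Proposition 5.1, there is a code $(P,\iota,\kappa)$ of some length $\ell$ with defect and $\operatorname{err}(x)$ at most $\eta$. We can take its old errors to be below their bounds by a margin independent of $\eta$. Let $a_0,\dots,a_{\ell-1}$ be the minimizers for $\operatorname{err}(x)$, and put $y_p=\beta^{-p}\kappa(a_p)$.

Choose an integer $K$ with $e^{2-K}\le\eta$. Then take $b,m,e,U$ from Lemma 6.1, with $\theta$ sufficiently small in terms of $\eta,\ell,K$. Finally take $S=nb$ with $n$ sufficiently large.

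*Step 1: a labelled code.* Give $\Omega=\{0,\dots,m-1\}^n$ the uniform measure. If $\omega_i=t<b$, we say that $\omega$ *marks* the site $ib+t$. Starting at each mark, lay consecutive *tiles* of length $\ell$ for as long as they fit before the next mark or the end of $[0,S)$.

For $Km\le g<S-\ell$ and $0\le p<\ell$, let $f_{g,p}$ be the event that $(g-Km,g]$ contains a mark, and that the distance from $g$ to the last such mark is $p$ modulo $\ell$. Except with probability $\eta+\ell/m$, the site $g$ lies in a tile, at the position $p$ for which $f_{g,p}$ occurs. So the tiles cover an expected fraction at least $1-2\eta$ of $[0,S)$.

Each tile carries translates of $\iota$ and $\kappa$. Put $k=\lfloor(1-\sqrt\eta)S/\ell\rfloor$ and $Q=P^{\otimes k}$. For each $\omega$, the spare-slot rule gives embeddings $\iota_\omega$ and $\kappa_\omega$ of $Q$. On each side, the fraction of $[0,S)$ not covered by successful tiles has mean at most $3\eta$. By Markov's inequality, the mean defects are at most $3\sqrt\eta$.

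Let $F=\mathbb M_m^{\otimes n}$, with diagonal $\mathbb C^\Omega$. Let $V\in N(S)\otimes F$ be the product of the $n$ commuting copies of $U$, the $i$-th acting in $N([ib,(i+1)b))$ and in the $i$-th factor of $F$. Define embeddings of $Q\otimes\mathbb C^\Omega$ by
$$\iota'(q\otimes\delta_\omega)=\iota_\omega(q)\otimes e_{\omega\omega},\qquad\kappa'(q\otimes\delta_\omega)=V^*\big(\kappa_\omega(q)\otimes e_{\omega\omega}\big)V.$$

For $g<S$, define $\tilde a_g\in Q\otimes\mathbb C^\Omega$ as follows. If $g$ is at position $p$ of tile number $t<k$ of $\omega$, put $\tilde a_g(\omega)=a_p^{(t)}$. Otherwise put $\tilde a_g(\omega)=0$. By (3.1) and (2.4), up to errors $O(\eta^{1/4})$ in root mean square over $g$,
$$\iota'(\tilde a_g)\approx\alpha^gx\otimes1,\qquad\kappa'(\tilde a_g)\approx Y_g:=V^*\Big(\sum_p\beta^gy_p\otimes f_{g,p}\Big)V. \tag{6.3}$$

A translate of a fixed local homogeneous element $z$ commutes with all but boundedly many factors of $V$. So (2.1) gives, uniformly in $g$ and $n$,
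$$\|V^*(\beta^gz\otimes1)V-\beta^gz\otimes1\|_2\to0\qquad(\theta\to0). \tag{6.4}$$
By approximation, this holds for every fixed homogeneous $z$. We require $\theta$ to be small enough for the $y_p$ and the $y_\nu$. Using the old minimizers in place of the $a_p$, we see that each old error has increased by at most $O(\eta^{1/4})$.

*Step 2: the $Y_g$ are close to translates of one element.* Let $\hat e_g$ and $\hat f_{g,p}$ be the images under $V^*(1\otimes\cdot)V$ of the events "$g$ is marked" and $f_{g,p}$. The $\hat e_g$ commute. The projection $\hat f_{g,p}$ is a Boolean function of $(\hat e_{g-i})_{0\le i<Km}$, and this function does not depend on $g$. These sites meet at most $Km/b+2$ blocks, so Lemma 6.1 gives
$$\sum_{0\le i<Km}\|\beta^{-g}(\hat e_{g-i})-\beta^{-i}(e)\otimes1\|_2^2\le(K+2)\theta.$$
Here $\beta$ acts trivially on $F$.

Put $g_0=Km$. Work in $N\otimes F\otimes F$, using the first copy of $F$ for $g$ and the second for $g_0$. By (6.2),
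$$\|\beta^{-g}(\hat f_{g,p})-\beta^{-g_0}(\hat f_{g_0,p})\|_2^2\le4(K+2)\theta.$$
Together with (6.4), this shows that $\|\beta^{-g}Y_g-\beta^{-g_0}Y_{g_0}\|_2\le\eta$ when $\theta$ is small. Put
$$y=(\mathrm{id}\otimes\operatorname{tr})(\beta^{-g_0}Y_{g_0})\in N.$$
This is a contraction of the same degree as $x$. Tracing out the second copy of $F$ gives
$$\|Y_g-\beta^gy\otimes1\|_2\le\eta\qquad(Km\le g<S-\ell). \tag{6.5}$$

*Step 3: removing $F$ and the label.* Since $\log|\Omega|\le\theta S$, (R2) embeds $F$ in an appended interval of length $\lceil2\theta S/h\rceil$ in each system, with defect tending to 0 as $n\to\infty$. By (2.3), the resulting homomorphisms from $M(S)\otimes F$ and $N(S)\otimes F$ contract $\|\cdot\|_2$. They send $z\otimes1$ to $z$ cut by the unit of the embedded $F$.

Fix a large $n$. Then $\iota'$ and $\kappa'$ become embeddings in $M$ and $N$ of defect at most $4\sqrt\eta$, and the estimates above persist.

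On either side, whenever the embedding succeeds, its label is the diagonal variable of an embedded flat cell. By (2.3), the diagonal variables of disjoint translates of a flat cell are independent and uniform, given which translates succeed. So both label processes are within $4\sqrt\eta$ in $\bar d$ of the uniform independent process.

We may therefore apply Lemma 4.1 on both sides, with $4\sqrt\eta$ in place of $\eta$ and with the *same* map $w$, of uniform law. This yields codes with lengths tending to infinity and defects tending to 0. Use the elements $\tilde a_g^{[t]}$ and their analogues for the old pairs. By (6.3) and (6.5), $\operatorname{err}(x,y)=O(\eta^{1/4})$, and the old errors have increased by $O(\eta^{1/4})$. For small $\eta$, these codes witness the enlarged list. ∎

## 7. Proof of Theorem A

**Sufficiency.** Choose countable generating sets of homogeneous contractions in $M$ and in $N$. Apply Proposition 6.2 alternately in the two directions. We obtain triples $(x_n,y_n,2^{-n})$, $n\ge1$, all of whose initial segments are admissible. We arrange that each generator of $M$ occurs infinitely often as an $x_n$, and each generator of $N$ infinitely often as a $y_n$.

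Let $X$ be a word whose letters are elements $\alpha^{g_i}(x_{n_i})$ or their adjoints. Let $Y$ be the corresponding word in the $\beta^{g_i}(y_{n_i})$. Then
$$|\varphi(X)-\psi(Y)|\le C\sum_i2^{-n_i}, \tag{7.1}$$
where $C$ depends only on the number and degrees of the letters.

To prove this, take a long code from a witness for an initial segment containing all the $n_i$. Translate both words by $g$, and average over the $g$ for which all $g+g_i$ lie in the code interval. Replace the letters, one at a time, by the images of their minimizers. By (2.1), the average change is at most $C\sum_i2^{-n_i}$. The new words are $\iota(a)$ and $\kappa(a)$ for one contraction $a\in P$. By (2.3), both of their expectations differ from $\varphi_P(a)$ by at most the defect. Passing along the witness proves (7.1).

If $x_n=x_{n'}$, then (7.1) gives $\|y_n-y_{n'}\|_2^2\le C'(2^{-n}+2^{-n'})$. So the partners of each generator of $M$ converge in $\|\cdot\|_2$ to a contraction in $N$ of the same degree. The same holds with $M$ and $N$ exchanged.

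Pair every generator with the limit of its partners. This gives two equally indexed families, one generating $M$ and the other generating $N$. By (2.1) and (7.1), their translates have identical joint \*-moments. Since the states are faithful and normal, the GNS construction gives a state-preserving isomorphism $M\to N$ intertwining $\alpha$ and $\beta$.

**Necessity.** A conjugacy intertwines the modular groups, so it preserves $\Gamma$. When $c=0$, the inequalities proved independently in Section 8 give $h=h_{\rm ab}$. So it also preserves $h$.

**Models.** For a tensor shift, let $p_n$ project onto the first $n$ eigenvectors of $\rho$ (onto all of them if $n\ge\dim\mathcal H$). Put $A_n=p_nB(\mathcal H)p_n+\mathbb C(1-p_n)$ and $M(I)=A_{|I|}^{\otimes I}$. This is an independent local structure with $h=S(\rho)$ and $c=0$. Its group $\Gamma$ is generated by the logarithms of the eigenvalue ratios.

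For a Connes–Størmer shift, let $M(I)$ be the neutral part of $\mathbb M_d^{\otimes I}$. This structure is independent, and its centres have polynomial dimension. So $h=S(\rho)$, $c=0$ and $\Gamma=0$. Every $h>0$ occurs.

Now let $\Gamma=\{u_1,u_2,\dots\}\ne0$ and $h>0$ be given, and fix a positive $u\in\Gamma$. The probability vectors proportional to $(1,e^{-ju},e^{-ju-u_i})$ have positive entropy tending to 0 as $j\to\infty$. Choose one for each $i$, with total entropy less than $h$. Then greedily add a sequence of further such vectors to make the total exactly $h$.

Their product measure is atomic, because $1-\max p\le H(p)$ for each probability vector $p$. Its atoms are the eigenvalues of a density $\rho$ with invariants $(h,\Gamma)$. The last assertion of Theorem A follows. ∎

## 8. Proof of Theorem B

We no longer assume (B) or $c=0$. We use Holevo's bound, monotonicity of quantum mutual information, and strong subadditivity; see [OP].

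**The bounds on $h_{\rm ab}$.** By (2.2), a maximal neutral partition of $M(n)$ gives a process of entropy at least $H(M(n))-H(Z(M(n)))$. For an independent structure, its entropy is $H(M(n))$. This gives the lower bounds.

Conversely, let $\xi$ be any neutral partition with commuting $\alpha^n$-translates. Let $p_w$ be the joint projections of its first $K$ translates, and let $E=E_{M(Kn)}$. Then
$$\mathbb P(w,w')=\varphi\big(p_wE(p_{w'})\big)$$
couples the law of $w$ with itself. Translates of $\xi$ far from both ends of $[0,Kn)$ are close to $M(Kn)$. So the expected normalized Hamming distance $\varepsilon_K$ of this coupling tends to 0.

Apply Holevo's bound to the states $\varphi(p_w\,\cdot)/\varphi(p_w)$ on $M(Kn)$ and the measurement $(E(p_{w'}))$. It gives $I(w:w')\le H(M(Kn))$. Fano's inequality gives $H(w\mid w')=o(K)$. Hence $h_{\rm ab}\le h$.

**Necessity of (B).** Suppose the system has an independent local structure, and define $E$ using that structure. Then $\alpha$ is mixing, so the process of $\xi$ is ergodic. The formula
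$$\varphi\Big(\prod_i\alpha^{iKn}(p_{w_i})\prod_i\alpha^{iKn}E(p_{w_i'})\Big)$$
couples this process with its independent $K$-blocking, at distance $\varepsilon_K$. By Shields' theorem, the process is Bernoulli. Quantum Bernoulli shifts have independent structures, so *every* local structure on them satisfies (B).

**Necessity of $c=0$.** Suppose one system has a local structure $M(\cdot)$ with constants $(h,c)$, and an independent local structure $N(\cdot)$ with constants $(h',c')$. We show that
$$2h'-c'\le2h-c. \tag{8.1}$$

Let $\mathcal J$ be the modular conjugation. For unital finite-dimensional $\sigma^\varphi$-invariant algebras $A$ and $B$, let $I(A:B)$ be the mutual information of $A$ and $\mathcal JB\mathcal J$ in the GNS vector state. When $B=A$, the joint state is a mixture of orthogonal pure states indexed by the centre. In general, the joint state is unchanged when $b\in B$ is replaced by $E_A(b)$. Hence
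$$I(A:B)\le I(A:A)=2H(A)-H(Z(A)).$$

Take $A=M(kn)$ and $B_t=\alpha^{tn}(N(n))$ for $t<k$. The $B_t$ are independent, so strong subadditivity gives
$$\sum_tI(A:B_t)\le I\Big(A:\bigvee_tB_t\Big)\le2H(A)-H(Z(A)).$$
For $t$ far from both ends, $E_A|_{B_t}$ is close to the identity in $\|\cdot\|_2$. Monotonicity and finite-dimensional continuity then give $I(A:B_t)\ge I(B_0:B_0)-o(1)$. Divide by $kn$, let $k\to\infty$, and then let $n\to\infty$. This proves (8.1).

For a quantum Bernoulli shift we may take $c'=0$ and $h'=h_{\rm ab}$. Then (8.1) says $c\le2(h-h_{\rm ab})$, so $c=0$ when $h=h_{\rm ab}$. The reverse implication in Theorem B is Theorem A. ∎

## 9. Proof of Corollary C

**1.** The first statement follows from Theorem A and the models in Section 7. If $\mathbb Z\subset G$, the Bernoulli action of $G$ is the tensor product, over the cosets $g\mathbb Z$, of copies of the shift. Apply the conjugacy on each coset. Since it commutes with $\mathbb Z$, the result does not depend on the coset representatives and is $G$-equivariant. It preserves the state, and hence the centralizer.

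**2.** Let the commuting interaction terms $\Phi_i$ be supported in $[i,i+r]$, and let $\varphi$ be the infinite-volume Gibbs state [Ar]. Let $M([a,b))$ be generated by the spins in $[a+r,b-r)$ and the $\Phi_i$ supported in $[a,b)$. The modular evolution of a spin involves only the terms that meet it, so $M([a,b))$ is invariant.

This algebra is the tensor product of the interior spins with a subalgebra of the $2r$ boundary spins. Hence $c=0$, and $h$ is the mean entropy, which is positive.

Cutting the chain at a bond removes a bounded term that commutes with the rest of the Hamiltonian. Comparing finite-volume densities and passing to the limit gives
$$C^{-1}\varphi(x)\varphi(y)\le\varphi(xy)\le C\varphi(x)\varphi(y)$$
for positive local $x,y$ on opposite sides of a cut. So the law of each centre process has a density, bounded above and below, with respect to the product of its past and future laws.

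If $T$ is an event in either one-sided tail, then $\mathbb P(T'\cap T)\ge C^{-1}\mathbb P(T')\mathbb P(T)$ for all cylinders $T'$, and hence for all events $T'$. Taking $T'=T^c$ shows that both tails are trivial. The two-sided tail is therefore trivial under the product law.

By reverse martingale convergence, the remote past and remote future become independent in total variation. So the process is weak Bernoulli, and hence Bernoulli [FO]. Theorem A applies. If $\Gamma=0$, the state is the trace and the system is already a tensor shift.

**3.** In each case we give an independent tracial local structure with $c=0$, and apply Theorem A.

*Jones projections* [Jo]. Let $M([a,b))$ be generated by $e_a,\dots,e_{b-2}$. Independence follows from the Markov property of the trace. The centre of $M(n)$ has dimension at most $n$. Minimal projections have trace between $\lambda^{-n/2}$ and $(n+1)\lambda^{-n/2}$, so $h=\frac12\log\lambda$. In particular, the Jones shift of index 4 is conjugate to the tracial 2-shift.

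*Canonical shifts* [Ch]. Let $(R_i)_{i\in\mathbb Z}$ be the Jones tunnel and tower, and put $M([a,b))=R_{2a}'\cap R_{2b}$. Independence holds because $R_{2b}$ is a factor. Finite depth bounds the dimension of the centres, and makes the traces of minimal projections in $M(n)$ comparable to $\lambda^{-n}$. So $h=\log\lambda$.

*Binary shifts* [NS]. Here the generators are symmetries $s_i$ that anticommute when $|i-j|\in X$ and otherwise commute. Put $r=\max X$, and let $M([a,b))$ be generated by the $s_i$ with $a\le i<b-r$. The canonical trace makes this structure independent. The exponents of a central word satisfy a linear recurrence of order $2r$, so $Z(M(n))$ has dimension $2^\nu$ with $\nu\le2r$. All summands have equal size and mass, so $H(M(n))=\frac12(n-r+\nu)\log2$.

**4.** In the tracial 3-shift, let $M(I)$ be spanned by the matrix units $e_{v,w}$ for which the words $v,w\in\{0,1,2\}^I$ agree after all zeros are deleted. This is the bond algebra of the $t$–$J_z$ chain [MM]. These algebras form an independent local structure on the von Neumann algebra $M$ that they generate.

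The diagonal matrix units are minimal in $M(n)$, so $h=\log3$. The centre records the word left after deleting zeros. Its length is binomial with mean $2n/3$, and its letters are independent fair bits. Hence $c=\frac23\log2>0$. By Theorem B, the system is not a quantum Bernoulli shift.

It remains to show that $M$ is a factor. Put $v_n=\sum_we_{0w,w0}\in M([-n,n])$, where $w$ runs over words of length $2n$. For every local element $a$ of the 3-shift, $v_na=\alpha(a)v_n$ for large $n$. So for $z\in Z(M)$,
$$\|(z-\alpha(z))v_n\|_2=\|v_nz-\alpha(z)v_n\|_2\to0.$$
The projection $v_nv_n^*$ is the event that site $-n$ shows 0. The square of the left side therefore tends to $\frac13\|z-\alpha(z)\|_2^2$. Thus $z$ is shift-invariant, and hence scalar. ∎
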